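# Global well-posedness of two-dimensional Kelvin–Voigt thermoviscoelasticity for all data of finite energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small-strain Kelvin–Voigt thermoviscoelasticity with inertia, viscous heating, thermal expansion, constant heat capacity and constant conductivity. In bounded planar domains, every initial state of finite energy generates a unique global solution. The solution conserves energy, obeys a smoothing estimate that depends only on the energy, and is classical for regular data. If the initial entropy is finite, it converges exponentially to equilibrium. The same argument gives global well-posedness of Frémond's full phase-field model in two dimensions.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded, connected, smooth domain and let $k>0$. Let $\mathbb D,\mathbb C$ be constant, symmetric, positive definite linear maps on symmetric matrices, and let $\mathbb B$ be a constant symmetric matrix. Write $\varepsilon(v)$ for the symmetric gradient and $Q(v)=\mathbb D\varepsilon(v):\varepsilon(v)$. The displacement $u$ and the absolute temperature $\theta$ solve

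$$
\begin{aligned}
&u_{tt}=\operatorname{div}\sigma, &&\sigma=\mathbb D\varepsilon(u_t)+\mathbb C\varepsilon(u)-\theta\mathbb B,\\
&\theta_t-k\Delta\theta=S, &&S=Q(u_t)-\theta\,\mathbb B:\varepsilon(u_t),\\
&u=0,\ \ \partial_\nu\theta=0\ \text{ on }\partial\Omega,\qquad &&(u,u_t,\theta)|_{t=0}=(u_0,u_1,\theta_0).
\end{aligned}\tag{1.1}
$$

The mass density and heat capacity have been scaled to one. The energy is

$$E=\int_\Omega \tfrac12|u_t|^2+\tfrac12\mathbb C\varepsilon(u):\varepsilon(u)+\theta .$$

### Previous results

In one dimension, global smooth solutions for large data go back to Dafermos and Hsiao [4, 5]. In higher dimensions, regular solutions of (1.1) without symmetry are known locally in time [2] and for small data [15]. Large-data results for modified systems assume a weakened thermal coupling or a heat capacity that grows with the temperature [1, 9, 12, 14]. In the plane, a heat capacity of order $\theta^\omega$ gives very weak solutions for $\omega>0$ [14] and regular solutions for $\frac12<\omega\le1$ [9].

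Winkler [18] describes large-data solvability of (1.1) itself as a standing open problem and proves the best result known to me. In every dimension he constructs generalized solutions, for which the heat equation is replaced by renormalized inequalities and an energy inequality. They involve a defect measure, which he removes in the plane. He also proves stabilization, without a rate. Fricke [8] adds quantitative lower bounds for the temperature. These results leave open regularity, uniqueness, conservation of energy and the validity of the heat equation, even in two dimensions.

### Results

Write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$ and put

$$N(t)=\|\theta(t)\|_2+\|\nabla u_t(t)\|_2 .$$

An *energy solution* of (1.1) is a pair $(u,\theta)$ with $\theta\ge0$ and the following properties.

* $(u,u_t,\theta)\in C([0,\infty);H_0^1\times L^2\times L^1)$, with the prescribed initial value.
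* $(u_t,\theta)$ is locally bounded on $(0,\infty)$ with values in $H_0^1\times L^2$, and $t^{1/2}N(t)\to0$ as $t\to0$.
* Both equations hold in distributions for $t>0$. The heat equation may be tested with any $\phi\in C_c^\infty(\overline\Omega\times(0,\infty))$ satisfying $\partial_\nu\phi=0$.

**Theorem 1.** *For every $(u_0,u_1,\theta_0)\in H_0^1\times L^2\times L^1$ with $\theta_0\ge0$, problem (1.1) has exactly one energy solution. It conserves $E$ and has the following properties.*

*(a) With $C$ depending only on $\Omega$, the coefficients and an upper bound for $E$,*
$$N(t)^2\le C(1+1/t)\qquad\text{for all }t>0.\tag{1.2}$$

*(b) If $u_0\in H^2$, $u_1\in H_0^1$ and $\theta_0\in L^2$, the solution is strong, in the sense of (3.4) below.*

*(c) Suppose $u_0,u_1,\theta_0\in C^{2+\alpha}(\overline\Omega)$ with $0<\alpha<1$, and that $u_0$, $u_1$, $\partial_\nu\theta_0$ and $\operatorname{div}\sigma|_{t=0}$ vanish on $\partial\Omega$. Then $u,u_t,\theta\in C^{2+\alpha,1+\alpha/2}(\overline\Omega\times[0,T])$ for every $T$.*

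*(d) If $\log\theta_0\in L^1$, there are $C,c>0$ such that*
$$\|u(t)\|_{H^1}+\|u_t(t)\|_2+\big\|\theta(t)-E/|\Omega|\big\|_1\le Ce^{-ct}.$$

The method also applies to Frémond's full phase-field model

$$
\theta_t+\theta\varphi_t-k\Delta\theta=\varphi_t^2,\qquad
\varphi_t-\Delta\varphi+F'(\varphi)=\theta,\qquad
\partial_\nu\theta=\partial_\nu\varphi=0.\tag{1.3}
$$

For this model, global strong solutions are known in one dimension [11], and entropic weak solutions are known when the conductivity grows with the temperature [6]. For constant conductivity, Lasarzik, Rocca and Schimperna [10] obtain entropic weak solutions, local strong solutions and weak–strong uniqueness. They state that global well-posedness is open in both two and three dimensions.

Put $X_T=C([0,T];L^2)\cap L^2(0,T;H^1)$.

**Theorem 2.** *Let $F\in C^3(\mathbb R)$, with $F$ and $F''$ bounded below. Let $0\le\theta_0\in L^2$ and $\varphi_0\in H^2$, with $\partial_\nu\varphi_0=0$. Then (1.3) has a unique global solution with these initial values such that $\theta,\varphi_t\in X_T$ and $\varphi\in C([0,T];H^2)$ for every $T$. Moreover $\|\theta(t)\|_2+\|\varphi_t(t)\|_2$ is bounded on $[0,\infty)$.*

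Neither theorem assumes smallness or symmetry. The three-dimensional problems are not settled here.

### The idea

The starting point is the method of Bonfanti, Colturato and Rossi [3] for adhesive contact. They test the heat equation with negative powers of $\theta$. The quadratic heat source then has a favourable sign and absorbs the thermal expansion term. The remaining power of $\theta$ is controlled by the superlinear growth of their conductivity.

For constant conductivity in the plane, that remainder is scale-critical. We use instead the scale-invariant negative power

$$\big(1+K(T-t)\theta\big)^{-1}.$$

Its time dependence controls the remainder where $(T-t)\theta$ is bounded, and diffusion controls it elsewhere. This yields

$$\int_{T-\tau}^T\!\int_\Omega\frac{\theta^2+|\varepsilon(u_t)|^2}{1+(T-t)\theta}\le C(E).$$

We then show that a singularity at time $T$ would make this integral diverge logarithmically.

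Several other ideas are borrowed. Summing a fixed cost over scales is in the spirit of Tao [17]. Dividing the differential inequality by $Y^2$ comes from Foias, Guillopé and Temam [7]. The variable $z$ in Section 3 is related to Pego's transformation [13].

We frequently use Korn's inequality and Ladyzhenskaya's inequality $\|f\|_4^2\le C\|f\|_2\|f\|_{H^1}$. Integrals without a domain are over $\Omega$.

## 2. A regularity principle

**Lemma 2.1.** *For all $M,\eta>0$ there is $L\ge1$ with the following property. If $0\le\theta\in H^1$, $\int\theta\le M$ and $0<a\le|\Omega|/(2M)$, then*
$$\int_{\{1+a\theta>L\}}\theta\le\eta\,G,\qquad G:=\int|\nabla\log(1+a\theta)|^2 .$$

*Proof.* We may assume $G\le M/\eta$, since otherwise the claim is trivial. For $j\ge1$ let $\Omega_j=\{1+a\theta>2^j\}$, and let $G_j$ be the contribution of $\Omega_j\setminus\Omega_{j+1}$ to $G$. By Chebyshev's inequality, $|\Omega_1|\le aM\le|\Omega|/2$.

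Let $f_j$ be $\log_2(1+a\theta)-j$, truncated to $[0,1]$. It vanishes on at least half of $\Omega$. The Sobolev–Poincaré and Cauchy–Schwarz inequalities therefore give, with $C_0=C_0(\Omega)$,
$$|\Omega_{j+1}|\le\|f_j\|_2^2\le C\|\nabla f_j\|_1^2\le C_0|\Omega_j|G_j .$$
Iterating and using the arithmetic–geometric mean inequality, we get $|\Omega_{j+1}|\le aM(C_0G/j)^j$.

Fix an integer $n\ge16C_0M/\eta$, so that $x:=2C_0G/n\le\frac18$. Then
$$\int_{\Omega_{n+1}}\theta\le\frac1a\sum_{j\ge n}2^{j+2}|\Omega_{j+1}|\le4M\sum_{j\ge n}x^j\le8Mx\le\eta G .$$
Take $L=2^{n+1}$. ∎

In the rest of this section, $\theta$ and $q$ are nonnegative functions on $\Omega\times(0,T]$. We assume that $\theta\in L^2(t_0,T;H^2)\cap H^1(t_0,T;L^2)$ for every $t_0>0$ and that, for some $b,M>0$,

$$\theta_t-k\Delta\theta+b\theta^2\ge q^2,\qquad\partial_\nu\theta=0,\qquad\sup_t\int\theta\le M.\tag{2.1}$$

We write $s=T-t$.

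**Lemma 2.2.** *There are $K\ge1$ and $\tau_0\in(0,1]$, depending only on $\Omega,k,b,M$, such that*
$$\int_{T-\tau}^T\!\int\frac{\theta^2+q^2}{1+s\theta}\le KM\qquad\text{whenever }0<\tau\le\tau_0,\ \ \tau<T.$$

*Proof.* Take $L$ from Lemma 2.1 with $\eta=k/(b+1)$. Put $K=2(b+1)L$ and $\tau_0=\min\{1,|\Omega|/(2MK)\}$. Define
$$\xi=Ks\theta,\qquad\Phi(t)=\frac1{Ks}\int\log(1+\xi).$$
Then $0\le\Phi\le M$, and
$$\Phi'=\int\frac{\theta_t}{1+\xi}+\frac1{Ks^2}\int\Big(\log(1+\xi)-\frac{\xi}{1+\xi}\Big).$$
The last integrand is at least $\frac12\xi^2/(1+\xi)^2$. Testing (2.1) with $(1+\xi)^{-1}$ thus gives

$$
\Phi'\ge\int\frac{\theta^2+q^2}{1+\xi}
+\frac{k}{Ks}\int|\nabla\log(1+\xi)|^2
+\frac K2\int\frac{\theta^2}{(1+\xi)^2}
-(b+1)\int\frac{\theta^2}{1+\xi}.
$$

The part of the last term over $\{1+\xi\le L\}$ is absorbed by the third term, by the choice of $K$. On $\{1+\xi>L\}$ we use $\theta^2/(1+\xi)\le\theta/(Ks)$. By Lemma 2.1 with $a=Ks$, this part is absorbed by the second term. Hence
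$$\Phi'\ge\int\frac{\theta^2+q^2}{1+Ks\theta}\ge\frac1K\int\frac{\theta^2+q^2}{1+s\theta}.$$
Integrate in time. ∎

**Proposition 2.3.** *Assume (2.1). Let $V(t)\in H^1$ be vector-valued, and let $Y$ be locally absolutely continuous on $(0,T]$. Suppose that for some $A\ge1$ and almost every $t$,*

1. *$|V|\le A(\theta+q)+r$ for some $r\ge0$ with $\|r\|_2\le A$;*
2. *$1\le Y\le A(1+\|V\|_2^2)$;*
3. *$Y'+A^{-1}\|V\|_{H^1}^2\le AY^2$.*

*Then $Y(T)\le C(1+1/T)$, where $C$ depends only on $\Omega,k,b,M,A$.*

*Proof.* Put $\tau=\min\{\tau_0,T/2\}$ and
$$\Gamma(t)=1+\int\frac{\theta^2+q^2}{1+s\theta}.$$
By Lemma 2.2, $\int_{T-\tau}^T\Gamma\le1+KM$.

*Step 1: a Nash-type inequality.* We have $|V|\le w_1+w_2$, where
$$w_1=r+A(\theta+q)\mathbf 1_{\{s\theta\le1\}},\qquad w_2=A(\theta+q)\mathbf 1_{\{s\theta>1\}}.$$
Clearly $\|w_1\|_2^2\le C\Gamma$. Where $s\theta>1$,
$$\theta+q\le\frac{(\theta+q)^2}{\theta}\le4s\,\frac{\theta^2+q^2}{1+s\theta},$$
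so $\|w_2\|_1\le Cs\Gamma$. Interpolating $\min\{|V|,w_2\}$ between $L^1$ and $L^4$ gives
$$\|V\|_2\le\|w_1\|_2+\|w_2\|_1^{1/3}\|V\|_4^{2/3}\le\|w_1\|_2+C\big(\|w_2\|_1\|V\|_2\|V\|_{H^1}\big)^{1/3}.$$
By Young's inequality and hypothesis 2,
$$Y\le C_1\Gamma+C_1s\Gamma\,\|V\|_{H^1}.\tag{2.2}$$

*Step 2: summation over scales.* Let $y=1/Y$ and $s_0=y(T)$. If $s_0\ge\tau$ we are done, so assume $s_0<\tau$. Hypothesis 3 gives
$$y'\ge-A+\frac{\|V\|_{H^1}^2}{AY^2}.\tag{2.3}$$
In particular $y(t)\le s_0+As$. From now on let $s_0\le s\le\tau$, so that $y\le(1+A)s$.

Put $\delta=1/(2C_1(1+A))$. At a time when $s\Gamma\le\delta$, we have $C_1\Gamma\le C_1\delta/s\le Y/2$. Then (2.2) gives $\|V\|_{H^1}\ge(1+A)Y$, and (2.3) gives $y'\ge1$. At all other times, $y'\ge-A$. In both cases
$$y'\ge1-\frac{1+A}{\delta}\,s\Gamma .$$
Divide by $s$, use $(y/s)'\ge y'/s$, and integrate over $[T-\tau,T-s_0]$. This yields
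$$\log\frac{\tau}{s_0}\le\frac{y(T-s_0)}{s_0}+\frac{1+A}{\delta}\int_{T-\tau}^T\Gamma\le(1+A)\Big(1+\frac{1+KM}{\delta}\Big).$$
Thus $Y(T)=1/s_0\le C/\tau$. ∎

## 3. Global strong solutions

### 3.1. Linear facts

Let $\mathcal A=-\operatorname{div}\mathbb D\varepsilon(\cdot)$ and $\mathcal C=-\operatorname{div}\mathbb C\varepsilon(\cdot)$, with Dirichlet conditions. By Korn's inequality and elliptic regularity, $\mathcal A$ is positive and self-adjoint on $L^2$, with domain $H^2\cap H_0^1$. The operator $P=\mathcal A^{-1}\mathcal C$ is bounded on $H_0^1$ and on $H^2\cap H_0^1$.

Put $v=u_t$ and $z=v+Pu$. The momentum equation becomes
$$u_t+Pu=z,\qquad z_t+\mathcal Az=-\mathbb B\nabla\theta+Pv.\tag{3.1}$$

For $0<t\le1$, the Neumann heat semigroup satisfies the standard estimates
$$
\begin{gathered}
\|e^{kt\Delta}f\|_{W^{1,3/2}}\le Ct^{-5/6}\|f\|_1,\\
\|\nabla e^{kt\Delta}f\|_4\le Ct^{-3/4}\|f\|_2,\qquad
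\|e^{kt\Delta}f\|_\infty\le Ct^{-1/2}\|f\|_2 .
\end{gathered}\tag{3.2}
$$
The spectral theorem, interpolation and duality give
$$
\begin{gathered}
\|e^{-t\mathcal A}f\|_{H^{3/2}}\le C\min\{t^{-3/4}\|f\|_2,\ t^{-11/12}\|f\|_{3/2}\},\\
\|e^{-t\mathcal A}\operatorname{div}f\|_2\le Ct^{-1/2}\|f\|_2 .
\end{gathered}\tag{3.3}
$$
We also use the embeddings $W^{1,3/2}\subset L^6$ and $H^{3/2}\subset W^{1,4}$.

### 3.2. Local solutions

A solution on $[0,T]$ is *strong* if
$$
\begin{gathered}
u\in C([0,T];H^2),\qquad\theta\in X_T,\\
v\in C([0,T];H_0^1)\cap L^2(0,T;H^2)\cap H^1(0,T;L^2).
\end{gathered}\tag{3.4}
$$
Then $\theta,\nabla v\in L^4(\Omega\times(0,T))$, so $S\in L^2(\Omega\times(0,T))$. Consequently $\theta$ has the regularity required in Section 2.

Take data as in Theorem 1(b), and let $T\le1$. Given $\theta\in X_T$, solve
$$v_t+\mathcal Av=-\mathcal C\Big(u_0+\int_0^tv\Big)-\mathbb B\nabla\theta,\qquad v(0)=u_1.\tag{3.5}$$
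The integral term is a small perturbation on short time intervals. Maximal $L^2$ regularity therefore shows that $\theta\mapsto v$ is a bounded affine map into the class (3.4), uniformly in $T$.

It follows that $\theta\mapsto S$ is bounded and Lipschitz from balls of $X_T$ into $L^2(\Omega\times(0,T))$, uniformly in $T$. The solution of the heat equation with source $S$ and initial value $\theta_0$ has $X_T$-norm at most $C(\|\theta_0\|_2+T^{1/2}\|S\|_{L^2L^2})$. The contraction principle gives a unique local strong solution. Its lifespan is bounded below in terms of $\|u_0\|_{H^2}+\|u_1\|_{H^1}+\|\theta_0\|_2$.

Testing with the negative part $\theta_-$ gives
$$\tfrac12\tfrac d{dt}\|\theta_-\|_2^2+k\|\nabla\theta_-\|_2^2\le C\|\nabla v\|_2\|\theta_-\|_4^2,$$
so $\theta\ge0$ by Ladyzhenskaya's and Gronwall's inequalities. Testing the two equations with $v$ and $1$ shows that $E$ is conserved.

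Choose $b>0$ such that $|\theta\,\mathbb B:\varepsilon(v)|\le\frac12Q(v)+b\theta^2$. Then (2.1) holds with $q=(Q(v)/2)^{1/2}$ and any positive $M\ge E$.

We will also need a comparison principle. Suppose $w\ge0$ satisfies $w_t-k\Delta w+bw^2\le0$, $\partial_\nu w=0$ and $w(0)\le\theta_0$. Testing the difference with $(w-\theta)_+$ shows that $w\le\theta$. In particular, for every $\ell>0$,
$$\theta(t)\ge e^{-b\ell t}\,e^{kt\Delta}\min\{\theta_0,\ell\}.\tag{3.6}$$

### 3.3. Proof of (1.2) for strong solutions

In this subsection, constants depend only on $\Omega$, the coefficients and an upper bound for $E$. Fix a time $T$ in the interval of existence and put $t_0=\max\{0,T-1\}$.

The energy bounds $Q(Pu)$ only in $L^1$, so we split off its effect. On $[t_0,T]$ solve
$$\hat\theta_t-k\Delta\hat\theta=Q(Pu),\qquad\hat z_t+\mathcal A\hat z=-\mathbb B\nabla\hat\theta,$$
with $\partial_\nu\hat\theta=0$ and zero data at $t_0$. By (3.2), (3.3) and Duhamel's formula,
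$$\|\hat\theta\|_{W^{1,3/2}}+\|\hat z\|_{H^{3/2}}\le C,\qquad\text{and hence}\qquad\|\hat\theta\|_4+\|\nabla\hat z\|_4\le C.$$

The remainders $\vartheta=\theta-\hat\theta$ and $\zeta=z-\hat z$ satisfy
$$\vartheta_t-k\Delta\vartheta=S-Q(Pu),\qquad\zeta_t+\mathcal A\zeta=-\mathbb B\nabla\vartheta+Pv .$$
Put $W=|\vartheta|+|\hat\theta|+|\nabla\zeta|+|\nabla\hat z|$ and
$$Y_0=1+\|\vartheta\|_2^2+\|\zeta\|_{H^1}^2,\qquad Z=1+\|\vartheta\|_{H^1}^2+\|\zeta\|_{H^2}^2 .$$
Since $v=z-Pu$, we have $|S-Q(Pu)|\le CW(W+|\nabla Pu|)$. Moreover
$$\|W\|_2^2+N^2\le CY_0,\qquad\|W\|_4^2\le C(Y_0Z)^{1/2}.$$

Testing the equations for the remainders with $\vartheta$ and $\mathcal A\zeta$ gives
$$\tfrac d{dt}\|\vartheta\|_2^2+2k\|\nabla\vartheta\|_2^2\le C\|W\|_4^2\big(\|W\|_2+1\big)\le CY_0Z^{1/2},$$
$$\tfrac d{dt}\int Q(\zeta)+\|\mathcal A\zeta\|_2^2\le C\|\nabla\vartheta\|_2^2+CY_0 .$$
For a small fixed $\delta>0$, the function $Y=1+\|\vartheta\|_2^2+\delta\int Q(\zeta)$ is comparable to $Y_0$ and satisfies
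$$Y'+cZ\le CY^2 .$$

Proposition 2.3 therefore applies on $(t_0,T]$ with
$$V=(\vartheta,\varepsilon(\zeta)),\qquad r=|\hat\theta|+|\nabla\hat z|+|\nabla Pu| .$$
It gives $N(T)^2\le CY(T)\le C(1+1/T)$, which is (1.2).

### 3.4. Continuation and classical regularity

Test the heat equation with $\theta$ and (3.5) with $\mathcal Av$. This gives
$$\tfrac d{dt}\|\theta\|_2^2+2k\|\nabla\theta\|_2^2\le CN^2\big(\|\theta\|_{H^1}+\|v\|_{H^2}\big),$$
$$\tfrac d{dt}\int Q(v)+c\|v\|_{H^2}^2\le C\|u\|_{H^2}^2+C\|\nabla\theta\|_2^2 .$$
Also $\frac d{dt}\|u\|_{H^2}^2\le2\|u\|_{H^2}\|v\|_{H^2}$. For small $\delta>0$, the quantity
$$U=\|\theta\|_2^2+\delta\Big(\int Q(v)+\|u\|_{H^2}^2\Big)$$
thus obeys $U'\le C(U+N^4)$. By (1.2), it cannot blow up in finite time. Hence every strong solution is global.

Now take data as in Theorem 1(c). We use the $L^p$ and Schauder theory for linear parabolic systems [16]. For compatible data, a source in $L^p$ gives a solution in $W_p^{2,1}$, and a source in $C^{\alpha,\alpha/2}$ gives a solution in $C^{2+\alpha,1+\alpha/2}$. This theory applies to (3.5), again by perturbation on short intervals. On $\Omega\times(0,T)$ we obtain successively:

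1. Since $S\in L^2$, we have $\theta\in W_2^{2,1}$. So $\nabla\theta\in L^4$, and $\theta\in L^p$ for all $p<\infty$.
2. Hence $v\in W_4^{2,1}$, so $\nabla v$ and $S$ lie in $L^p$ for all $p<\infty$.
3. Hence $\theta\in W_p^{2,1}$ for all $p<\infty$, so $\theta,\nabla\theta\in C^{\alpha,\alpha/2}$.
4. Hence $v$, and then $u$ and $\theta$, lie in $C^{2+\alpha,1+\alpha/2}$.

Strong solutions are energy solutions. Parts (b) and (c) will therefore follow from the uniqueness proved in Section 4.2.

## 4. Data of finite energy

### 4.1. Existence

Let $t_*=\min\{t,1\}$. For strong solutions, (1.2) gives $\|S(t)\|_1\le C/t_*$ and $\|Pv(t)\|_2\le Ct_*^{-1/2}$. The energy bounds $\|\theta\|_1$ and $\|z\|_2$. Apply Duhamel's formula on $[t-t_*/2,t]$, first to $\theta$ and then to $z$. By (3.2) and (3.3),
$$\|\theta(t)\|_{W^{1,3/2}}\le Ct_*^{-5/6},\qquad\|z(t)\|_{H^{3/2}}\le Ct_*^{-3/4}.\tag{4.1}$$
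Here $C$ depends on the data only through a bound for $E$.

Given data of finite energy, approximate $(u_0,u_1)$ in $H_0^1\times L^2$ by smooth compactly supported functions, and put $\theta_0^n=\min\{\theta_0,n\}+1/n$. Let $(u^n,\theta^n)$ be the corresponding global strong solutions.

**Compactness.** On compact subsets of $(0,\infty)$, the equations bound $z_t^n$ in $H^{-1}$ and $\theta_t^n$ in $(W^{1,3})^*$. By (4.1) and the Arzelà–Ascoli theorem, along a subsequence,
$$(z^n,\theta^n)\to(z,\theta)\quad\text{in }C_{\rm loc}((0,\infty);H_0^1\times L^2).$$
Next,
$$u^n(t)=e^{-tP}u_0^n+\int_0^te^{-(t-s)P}z^n(s)\,ds,\qquad\|z^n(s)\|_{H^1}\le Cs_*^{-1/2}.$$
By dominated convergence, $u^n\to u$ in $C([0,T];H_0^1)$ for every $T$. Hence $v^n=z^n-Pu^n\to v=u_t$ in $C_{\rm loc}((0,\infty);H_0^1)$.

We can now pass to the limit in both equations and in (1.2), (3.6) and (4.1). The energy at every $t>0$ equals that of the data.

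**Initial values.** Since $\|v_t^n\|_{H^{-1}}\le Ct_*^{-1/2}$, we have $v(t)\rightharpoonup u_1$ in $L^2$ as $t\to0$. Letting $t\to0$ and then $\ell\to\infty$ in (3.6) gives
$$\|(\theta_0-\theta(t))_+\|_1\to0 .$$
Thus each of the three parts of the energy is lower semicontinuous at $t=0$. Their sum is constant, so each part converges to its initial value. It follows that $v(t)\to u_1$ in $L^2$ and $\theta(t)\to\theta_0$ in $L^1$.

**The condition $t^{1/2}N(t)\to0$.** Fix $\tau>0$. Apply the inequalities
$$\|f\|_2\le\|f\|_1^{2/5}\|f\|_6^{3/5},\qquad\|f\|_{H^1}\le C\|f\|_2^{1/3}\|f\|_{H^{3/2}}^{2/3}$$
to $\theta(t)-\theta(\tau)$ and $z(t)-z(\tau)$, respectively. By (4.1),
$$\limsup_{t\to0}t^{1/2}N(t)\le C\|\theta_0-\theta(\tau)\|_1^{2/5}+C\|z(0)-z(\tau)\|_2^{1/3}.$$
The right side tends to zero with $\tau$. So $(u,\theta)$ is an energy solution that conserves $E$ and satisfies (a).

### 4.2. Uniqueness

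The source $S$ is not known to be integrable up to $t=0$, so we work with $e=\theta+\frac12|v|^2$. Test the momentum equation with $v\phi$ and add the heat equation. For $t>0$ and smooth $\phi$ with $\partial_\nu\phi=0$, this gives
$$\frac d{dt}\int e\phi=\int e(\phi_t+k\Delta\phi)-J\cdot\nabla\phi-R\phi,\tag{4.2}$$
where $J=\sigma v-\frac k2\nabla|v|^2$ and $R=\mathbb C\varepsilon(u):\varepsilon(v)$.

Consider two energy solutions with the same data. Mark the second with a tilde and write $[f]=f-\tilde f$. On $(0,T)$, with $T\le1$, put
$$m=\|[\theta]\|_2+\|\nabla[v]\|_2+t^{-1/2}\big(\|[v]\|_2+\|\nabla[u]\|_2\big),$$
$$\eta=\sup_{0<t\le T}t^{1/2}(1+N+\tilde N).$$
Then $T^{1/2}\le\eta$, and $\eta\to0$ as $T\to0$. We take $T$ so small that $\eta\le1$.

For scalar or $L^2$-valued functions of time, define
$$\|g\|_*^2=\int_0^Tt^{1/4}\|g(t)\|^2\,dt .$$
Since $m\le Ct^{-1/2}$, we have $\|m\|_*<\infty$. Also $\|g(r\,\cdot)\|_*\le r^{-5/8}\|g\|_*$ for $0<r<1$. Substituting $s=rt$ and using Minkowski's inequality, we see that the operators
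$$I_1g=t^{-1/2}\int_0^t(t-s)^{-1/2}g(s)\,ds,\qquad I_2g=\int_0^t(t-s)^{-3/4}s^{-1/4}g(s)\,ds$$
are bounded for $\|\cdot\|_*$, uniformly in $T$.

**The mechanical part.** We have $[v]_t+\mathcal A[v]=\operatorname{div}f$, with $f=\mathbb C\varepsilon([u])-[\theta]\mathbb B$. By (3.3) and the bound for $I_1$,
$$\|t^{-1/2}[v]\|_*\le C\|f\|_* .$$
Multiply the energy inequality $\frac d{dt}\|[v]\|_2^2+c\|\nabla[v]\|_2^2\le C\|f\|_2^2$ by $t^{1/4}$ and integrate. Together with the previous bound, this gives $\|\nabla[v]\|_*\le C\|f\|_*$. Finally,
$$\|\nabla[u](t)\|_2\le\int_0^tm\le Ct^{3/8}\|m\|_* .$$
Altogether,
$$\|m\|_*\le C\|[\theta]\|_*+CT^{1/2}\|m\|_* .\tag{4.3}$$

**The thermal part.** Ladyzhenskaya's inequality gives
$$\|v\|_4+\|\tilde v\|_4\le C\eta^{1/2}t^{-1/4},\qquad\|[v]\|_4\le Ct^{1/4}m .$$
Hence
$$\|[J]\|_{4/3}\le C\eta^{1/2}t^{-1/4}m,\qquad\|[R]\|_1\le Cm,\qquad\big\|[|v|^2]\big\|_2\le C\eta^{1/2}m .$$

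In the difference of the identities (4.2), take $\phi(s)=e^{k(t-s)\Delta}\phi_0$, where $\phi_0$ is a finite combination of Neumann eigenfunctions. There is no initial term, because $[e](s)\to0$ in $L^1$ as $s\to0$. Use (3.2) and the inequality $(t-s)^{-1/2}\le T^{1/2}(t-s)^{-3/4}s^{-1/4}$. By duality,
$$\|[e](t)\|_2\le C\eta^{1/2}(I_2m)(t).$$
Therefore $\|[\theta]\|_*\le C\eta^{1/2}\|m\|_*$.

Combined with (4.3), this forces $m=0$ when $T$ is small. The argument can be restarted at any time up to which the solutions agree. By continuity, they agree for all time. This completes the proof of Theorem 1 except for (d).

## 5. Exponential convergence

We first prove (d) for strong solutions with $\inf\theta_0>0$. The constants will depend on the data only through an upper bound for $E$ and a lower bound for $\int\log\theta_0$. The general case then follows from the approximation in Section 4.1.

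By (3.6), $\theta$ is bounded away from zero on bounded time intervals. Since $\int\mathbb B:\varepsilon(v)=0$, testing with $1/\theta$ gives
$$\frac d{dt}\int\log\theta=\Pi:=\int k|\nabla\log\theta|^2+\frac{Q(v)}\theta .$$
Denote spatial means by a bar. By Jensen's inequality, $\bar\theta\ge\exp\overline{\log\theta_0}\ge c$.

Let $\theta_\infty=E/|\Omega|$, and let $E_m=E-\int\theta$ be the mechanical energy. Put $h(r)=r-1-\log r$ and
$$H=\theta_\infty\int(\log\theta_\infty-\log\theta)=E_m+\theta_\infty\int h(\theta/\theta_\infty).$$
Then $H'=-\theta_\infty\Pi$. Since $h(r)\ge(\sqrt r-1)^2$,
$$\|u\|_{H^1}^2+\|v\|_2^2+\|\theta-\theta_\infty\|_1^2\le CH.\tag{5.1}$$

For $t\ge1$, estimate (1.2) bounds $\|\theta\|_2$. The Korn, Sobolev and Hölder inequalities then give
$$\|v\|_2^2\le C\|\varepsilon(v)\|_{4/3}^2\le C\|\theta\|_2\,\Pi\le C\Pi,$$
$$\|\theta-\bar\theta\|_2^2\le C\|\nabla\theta\|_1^2\le C\|\theta\|_2^2\,\Pi\le C\Pi .$$
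Next, $\log\theta_\infty-\log\bar\theta\le(\theta_\infty-\bar\theta)/\bar\theta\le CE_m$. Jensen's inequality for $r\log r$ and Poincaré's inequality give
$$\bar\theta\,\big(\log\bar\theta-\overline{\log\theta}\big)\le\frac1{|\Omega|}\int(\theta-\bar\theta)\big(\log\theta-\overline{\log\theta}\big)\le C\Pi .$$
These bounds imply $H\le C(\Pi+\|u\|_{H^1}^2)$.

Finally, let $I=\int u\cdot v+\frac12Q(u)$. Then $|I|\le CH$, and
$$I'=\|v\|_2^2-\int\mathbb C\varepsilon(u):\varepsilon(u)+\int(\theta-\bar\theta)\,\mathbb B:\varepsilon(u)\le C\Pi-c\|u\|_{H^1}^2 .$$
For small $\delta>0$, the function $H+\delta I$ is comparable to $H$ and satisfies
$$(H+\delta I)'\le-c(H+\delta I)\qquad\text{for }t\ge1 .$$
Since $H\le H(0)\le C$ on $[0,1]$, part (d) follows from (5.1). ∎

## 6. Proof of Theorem 2

Fix $\lambda\ge0$ with $F''\ge-\lambda$.

**Step 1: $F''$ and $F'''$ bounded.** Put $p=\varphi_t$ and $S=p^2-\theta p$. Consider the system
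$$\theta_t-k\Delta\theta=S,\qquad p_t-\Delta p-k\Delta\theta=S-F''\Big(\varphi_0+\int_0^tp\Big)p,\tag{6.1}$$
in weak form, with Neumann conditions and $p(0)=\Delta\varphi_0-F'(\varphi_0)+\theta_0$.

The linear part is triangular. The right sides are bounded and Lipschitz from balls of $X_T\times X_T$ into $L^2(\Omega\times(0,T))$. As in Section 3.2, there is a unique local solution. It continues as long as $\|\theta\|_2+\|p\|_2$ stays bounded, and it satisfies $\theta\ge0$.

Subtracting the equations in (6.1) and integrating in time recovers (1.3). Elliptic regularity then gives $\varphi\in C([0,T];H^2)$. Conversely, differentiating the second equation of (1.3) gives (6.1).

The energy $\int\theta+\frac12|\nabla\varphi|^2+F(\varphi)$ is conserved, so $\int\theta$ is bounded. Since $S\ge\frac12p^2-\frac12\theta^2$, condition (2.1) holds with $b=\frac12$ and $q=|p|/\sqrt2$.

Put $V=(\theta,p)$ and $Y=1+\|\theta\|_2^2+k^{-1}\|p\|_2^2$. Testing (6.1) with $\theta$ and $p/k$ gives
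$$Y'+k\|\nabla\theta\|_2^2+k^{-1}\|\nabla p\|_2^2\le C\|V\|_3^3+CY\le CY\|V\|_{H^1}+CY .$$
Hence $Y'+c\|V\|_{H^1}^2\le CY^2$. This bounds $Y$ for a short time in terms of $Y(0)$, and Proposition 2.3 bounds it afterwards. The solution is therefore global, and $Y\le C$ on $[0,\infty)$.

Testing $-\Delta\varphi+F'(\varphi)=\theta-p$ with $-\Delta\varphi$ gives
$$\|\Delta\varphi\|_2^2\le\|\theta-p\|_2^2+2\lambda\|\nabla\varphi\|_2^2\le C .$$
Since $\|\varphi_t\|_2\le C$ as well, we conclude that
$$\|\varphi(t)\|_\infty\le C_2(1+t).\tag{6.2}$$
The bound for $Y$ and the constant $C_2$ depend on $F$ only through $\lambda$, a lower bound for $F$, the initial energy and $\|p(0)\|_2$.

**Step 2: general $F$.** Let $\ell>\|\varphi_0\|_\infty$. Choose a smooth $\chi:\mathbb R\to[0,1]$ that vanishes on $[-\ell,\ell]$ and equals one outside $[-\ell-1,\ell+1]$. Define $F_\ell$ by
$$F_\ell=F\ \text{ on }[-\ell,\ell],\qquad F_\ell''=(1-\chi)F''+\chi\Lambda .$$
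Take the constant $\Lambda$ so large that $\Lambda\ge|F''|$ on $[-\ell-1,\ell+1]$ and $\pm F_\ell'(\pm(\ell+1))\ge0$. Then $F_\ell\ge\inf F$ and $F_\ell''\ge-\lambda$, and $F_\ell''$ and $F_\ell'''$ are bounded.

Step 1 applies to $F_\ell$, and the bound for $Y$ and the constant in (6.2) are independent of $\ell$. For $\ell>C_2(1+T)$, the resulting solution solves the original problem on $[0,T]$.

Any two solutions in the stated class have $\varphi$ bounded on $[0,T]$. They therefore solve the same truncated problem for large $\ell$, and so they coincide. ∎

## References

1. D. Blanchard, O. Guibé, Existence of a solution for a nonlinear system in thermoviscoelasticity, *Adv. Differential Equations* 5 (2000).
2. E. Bonetti, G. Bonfanti, Existence and uniqueness of the solution to a 3D thermoviscoelastic system, *Electron. J. Differential Equations* (2003).
3. G. Bonfanti, M. Colturato, R. Rossi, Global existence for a highly nonlinear temperature-dependent system modeling nonlocal adhesive contact, arXiv preprint (2021).
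4. C. M. Dafermos, Global smooth solutions to the initial-boundary value problem for the equations of one-dimensional nonlinear thermoviscoelasticity, *SIAM J. Math. Anal.* 13 (1982).
5. C. M. Dafermos, L. Hsiao, Global smooth thermomechanical processes in one-dimensional nonlinear thermoviscoelasticity, *Nonlinear Anal.* 6 (1982).
6. E. Feireisl, H. Petzeltová, E. Rocca, Existence of solutions to a phase transition model with microscopic movements, *Math. Methods Appl. Sci.* 32 (2009).
7. C. Foias, C. Guillopé, R. Temam, New a priori estimates for Navier–Stokes equations in dimension 3, *Comm. Partial Differential Equations* 6 (1981).
8. T. Fricke, Quantitative positivity properties of the temperature in multi-dimensional thermoviscoelastic systems, arXiv:2610.31124.
9. J. A. Gawinecki, W. M. Zajączkowski, Global regular solutions to two-dimensional thermoviscoelasticity, *Commun. Pure Appl. Anal.* 15 (2016).
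10. R. Lasarzik, E. Rocca, G. Schimperna, Weak solutions and weak-strong uniqueness for a thermodynamically consistent phase-field model, arXiv:1907.12816.
11. F. Luterotti, U. Stefanelli, Existence result for the one-dimensional full model of phase transitions, *Z. Anal. Anwendungen* 21 (2002).
12. I. Pawłow, W. M. Zajączkowski, Global regular solutions to a Kelvin–Voigt type thermoviscoelastic system, *SIAM J. Math. Anal.* 45 (2013).
13. R. L. Pego, Phase transitions in one-dimensional nonlinear viscoelasticity: admissibility and stability, *Arch. Rational Mech. Anal.* 97 (1987).
14. T. Roubíček, Thermo-visco-elasticity at small strains with $L^1$-data, *Quart. Appl. Math.* 67 (2009).
15. Y. Shibata, Global in time existence of small solutions of nonlinear thermoviscoelastic equations, *Math. Methods Appl. Sci.* 18 (1995).
16. V. A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, *Trudy Mat. Inst. Steklov.* 83 (1965).
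17. T. Tao, Quantitative bounds for critically bounded solutions to the Navier–Stokes equations, *Proc. Sympos. Pure Math.* 104 (2021).
18. M. Winkler, Global solvability and stabilization in multi-dimensional small-strain nonlinear thermoviscoelasticity, arXiv:2602.05964.
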